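\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ca}{\mathcal A}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\ct}{\mathcal T}
\newcommand{\cy}{\mathcal Y}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pf}[1][]{\noindent{\it Proof#1 :} }
\newcommand{\cqfd}{\hfill $\square$\medskip}

\newtheorem{definition}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\title{Disc bundles and hyperbolic Hamiltonian diffeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}
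\begin{document}
\maketitle

\begin{abstract}
We show that every closed connected symplectic manifold of dimension at least six carries a smooth Hamiltonian diffeomorphism whose Lyapunov exponents are all non-zero. It can be taken Bernoulli, with simple Lyapunov spectrum, and arbitrarily close to the identity. The construction takes place in a chain of symplectic disc bundles which fills the volume of the manifold.
\end{abstract}

\section*{Introduction}
In \cite{K79}, Katok constructed on every closed surface a smooth area-preserving Bernoulli diffeomorphism which is {\it hyperbolic}: its Lyapunov exponents are non-zero almost everywhere. In higher dimensions, volume-preserving Bernoulli diffeomorphisms were soon found on all manifolds \cite{BFK}. Removing their zero exponents took twenty more years, and was achieved by Dolgopyat and Pesin \cite{DP}. These constructions rest on skew products and time changes which do not respect a symplectic form. They leave aside the other natural generalization of Katok's theorem: does every closed symplectic manifold carry a hyperbolic symplectomorphism? We answer this question in dimension at least six.

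\begin{thm}\label{main}
Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n\geq 6$. Every $C^\infty$-neighbourhood of the identity contains a Hamiltonian diffeomorphism which is Bernoulli for the volume $\om^n$, and whose $2n$ Lyapunov exponents are non-zero and pairwise distinct.
\end{thm}

Let us compare with the literature. Symplectomorphisms close to the identity with positive metric entropy were found by Burago--Ivanov in dimension at least six \cite{BI} and by Berger--Turaev on the disc \cite{BT}; see also \cite{BCI}. In these works the exponents are controlled only on a set of positive volume. The conjugation method gives ergodic examples in the presence of a torus action \cite{K73,LS}, but they have zero entropy. Marin removes zero exponents from certain partially hyperbolic symplectomorphisms with two-dimensional center \cite{Ma}. A general $M$ has neither of these structures. Genericity does not help either, since a $C^1$-generic symplectomorphism which is not Anosov has a zero exponent almost everywhere \cite{Bo}.

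The idea of working in a model of full volume comes from Opshtein's paper \cite{Op}. Following Biran \cite{Bi}, he trades a polarized manifold for an explicit disc bundle over a symplectic hypersurface, at the cost of a skeleton of zero volume. His main point is that such a domain inherits the flexibility of the hypersurface which supports it. Our model is also made of disc bundles, over an open hypersurface, chosen for its dynamics: the cotangent bundle of $N=N_0\times\T^{n-3}$, where $N_0$ is a hyperbolic surface. Its flexibility is supplied by the corrugations of Nash and Kuiper, whereas \cite{Op} uses Liouville flows and holomorphic curves. We obtain the following decomposition (chains are defined in section \ref{chainsec}).

\begin{thm}\label{dec}
Every connected symplectic manifold of finite volume and dimension $2n\geq 6$ contains an embedded infinite chain of disc bundles, supported by $T^*N$, whose complement has zero volume.
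\end{thm}

Theorem \ref{main} has a counterpart for flows. Katok's ergodic Finsler metrics on spheres \cite{K73} have zero entropy, and the metrics of \cite{BI} have positive entropy but are not ergodic.

\begin{thm}\label{reeb}
Let $\alpha_0$ be a contact form on a closed connected manifold of dimension at least $7$, whose Reeb flow is a free circle action. There are functions $f$, arbitrarily $C^\infty$-close to $1$, such that the Reeb flow of $f\alpha_0$ is Bernoulli and has no zero exponent transversally to the flow. In particular the round metric of $S^d$, $d\geq 4$, is a $C^\infty$-limit of (non-reversible) Finsler metrics with hyperbolic Bernoulli geodesic flows.
\end{thm}

The method says nothing in dimension four, where $N$ would be a circle. Several of its dynamical ingredients are borrowed. The cotangent bundle of a hyperbolic surface is the source of entropy in \cite{BI}. Successive perturbations of a map which is partially hyperbolic on an open set appear in \cite{HPT}. Accessibility is created with small quadrilaterals as in \cite{DW}, and it yields ergodicity by \cite{BW}. Exponents are produced at second order as in \cite{SW,Do}, by an isotropic noise as in \cite{DK}. The central bundle has dimension $2n-2$ here, and all its exponents must be moved at once.

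Section \ref{chainsec} describes the chains and a flow on them, and section \ref{decsec} proves theorem \ref{dec}. In section \ref{dynsec} we deduce theorems \ref{main} and \ref{reeb} from one lemma on the central exponents. This lemma is the subject of section \ref{hardsec}. Throughout, $\om(X_f,\cdot)=-df$ and $\phi_f^t$ is the flow of $X_f$.

\section{Chains of disc bundles}\label{chainsec}
\subsection{Description.}
For a Riemannian manifold $(Q,k)$, let $D^*(Q,k)\subset T^*Q$ be the closed unit codisc bundle. Its volume is a dimensional constant times $\vol(Q,k)$. If a diffeomorphism $\psi:Q'\to Q$ satisfies $\psi^*k\geq k'$, its cotangent lift embeds $D^*(Q',k')$ symplectically into $D^*(Q,k)$.

Fix $n\geq 3$, a closed oriented surface $N_0$ of curvature $-1$, and the product metric $g$ on $N=N_0\times \T^{n-3}$. Successive rotations of $N_0\subset\R^3$ embed $N$ as a hypersurface of $\R^n$. We write $x$ for the last coordinate of $N\times\R$ and $p$ for a covector.

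\begin{definition}
Given finite or infinite sequences $0=x_0<x_1<\dots$ and $a_i>0$, the associated chain is
$$
\ck=\bigcup_i\{x_{i-1}\leq x\leq x_i,\ |p|\leq a_i\}\subset T^*(N\times\R).
$$
An embedding of $\ck$ is a map whose restriction to each finite subchain extends to a symplectic embedding of a neighbourhood of this subchain.
\end{definition}

The $i$-th link is $D^*\big(N\times[x_{i-1},x_i],a_i^2(g+dx^2)\big)$. Its interior is a bundle of symplectic discs (rectangles of $T^*\R$) over a domain of the symplectic hypersurface $T^*N$.

\subsection{Coordinates.}
Write $p=(\xi,\eta)$ with $\xi\in T^*N_0$ and $\eta\in\R^{n-2}$, and put $\rho=|\xi|$. The set $\{\rho>0\}$ is the product of the unit cotangent bundle $Y=\pi_1(N_0)\backslash \mathrm{PSL}_2(\R)$ with the flat manifold of the pairs
$$
\zeta=(\rho,w),\qquad \rho>0,\quad w\in T^*(\T^{n-3}\times\R).
$$
We identify all tangent spaces of the latter with $E=\R^{2n-3}$, and call $\pi$ the projection of tangent vectors to $E$. On $Y$, the matrices $X=\mathrm{diag}(\frac12,-\frac12)$, $U=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $S=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ generate the geodesic flow and the unstable and stable horocycle flows. If $X^w_f$ denotes the Hamiltonian vector field in the variable $w$, then
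\begin{equation}\label{ham}
X_f=\partial_\rho f\,X-Xf\,\partial_\rho+X_f^w+\frac1{2\rho}(Uf\,S-Sf\,U).
\end{equation}
We call {\it central} the directions of $E^c_0=\R X\oplus E$. For a function $f$, we denote by $|f|_*$ the sum of the absolute values of its central derivatives of order $0$ to $3$. Finally, we fix a non-periodic point $y_0$ of the geodesic flow. In the local coordinates $y_0e^{tX}e^{sS}e^{uU}$, the volume of $Y$ is $dy=dt\,ds\,du$ and
\begin{equation}\label{box}
U=\partial_u,\qquad X=\partial_t+u\partial_u-s\partial_s,\qquad S=\partial_s-2uX+u^2\partial_u .
\end{equation}

\subsection{A flow on the chain.}
\begin{prop}\label{flow}
Let $\ck$ be an infinite chain embedded in a closed manifold $M$. There are an arbitrarily small $H\in C^\infty(M)$ and a connected invariant open set $\cy=Y\times Z$, of full volume in $\ck$, on which $\phi^t_H$ covers a flow $\Phi^t$ of $Z$. The time-one map has the form
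$$
F_0(y,\zeta)=\big(ye^{T(\zeta)X},\Phi(\zeta)\big),\qquad T>0,\quad \Phi=\Phi^1 .
$$
Moreover:
\begin{enumerate}
\item[i)] $\Phi^t$ has a smooth first integral $G>0$ such that the sets $\{G\geq c\}$, $c>0$, are compact.
\item[ii)] There are a continuous function $\tau$ of $G$ with $0<\tau\leq T$, and Euclidean norms on $E^c_0$ depending continuously on $\zeta$, such that $\|DF_0^{\pm1}|_{E^c_0}\|\leq e^{\tau/10}$.
\item[iii)] On some non-empty open set $Z_0\subset Z$, $T$ is constant and $\Phi^t=\id$.
\end{enumerate}
\end{prop}

\pf Cut each interval $[x_{i-1},x_i]$ into five equal parts. Let $\chi_i$ rise from $0$ to $1$ on the first part and fall back to $0$ on the fifth. Let $\chi_i^+$ rise from $0$ to $1$ on the fourth part and fall back to $0$ on the second part of the next interval. These smooth functions are locally constant elsewhere, and we take their derivatives non-zero inside the parts where they vary. Put $\beta_a=\exp(-1/(a^2-|p|^2))$ for $|p|<a$ and $\beta_a=0$ otherwise. Define $H=-h$, where
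$$
h=\sum_i c_i\big(\beta_{a_i}\chi_i+\beta_{\min(a_i,a_{i+1})}\chi_i^+\big),\qquad c_i>0 .
$$
In the very first term, we modify $\beta_{a_1}$ near a point $(\rho,\eta)=(\rho_0,0)$, $0<\rho_0<a_1$, so that it becomes equal to its affine part there. This change is $C^1$-small, and it gives iii) over the third part of $[x_0,x_1]$.

Each term is supported in a finite subchain, so it extends by zero to a smooth function on $M$. If the $c_i$ decrease fast enough, $H$ is smooth and small, and $G=\rho h$ satisfies i) on the connected set $Z=\{\rho>0,\ h>0\}$. Since $\partial_\rho H>0$ on $Z$, formula (\ref{ham}) gives the form of $F_0$.

The function $\rho$ and the momenta of $\T^{n-3}$ are first integrals, and $H$ does not depend on the conjugate variables. So $DF_0|_{E^c_0}$ is block triangular, and its only non-trivial diagonal block comes from an autonomous flow in the plane $T^*\R$. At a given $x$, at most one of the functions $\chi_i,\chi_i^+$ has a non-zero derivative, and the second derivatives of the others vanish. Since the functions $\beta_a$ are non-negative, $\partial_xh=0$ implies $d(\partial_x h)=0$. The planar block is therefore unipotent at the zeros of the planar vector field. Elsewhere it preserves the area and this vector field, so its exponents vanish by recurrence. Thus all the invariant measures on a compact invariant set have zero central exponents. By the semi-uniform subadditive ergodic theorem \cite{Sc}, $\|DF_0^i|_{E^c_0}\|$ grows subexponentially, uniformly on such a set.

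Choose $\tau$. On each compact set $\{c\leq G\leq c'\}$, the quadratic form $\sum_{i\in\mathbb Z}e^{-|i|\min\tau/5}|DF_0^iv|^2$ satisfies ii). We glue these forms by a partition of unity in the invariant variable $G$. \cqfd

\section{A decomposition theorem.}\label{decsec}
\subsection{Proof of theorem \ref{dec}.}
The flexibility of the supporting hypersurface enters through the next lemma. It says that a definite fraction of any codisc bundle over $N\times[0,1]$ is filled by a chain.

\begin{lemma}\label{crumple}
There is $c>0$, depending only on $n$, with the following property. For every metric $m$ on $N\times[0,1]$, there are a positive step function $a$ on some interval $[0,\ell]$ and a diffeomorphism $\psi:N\times[0,\ell]\to N\times[0,1]$, equal to the identity near $x=0$, such that
$$
\psi^*m\geq a^2(g+dx^2),\qquad \vol(g)\int_0^\ell a^n\,dx\geq c\,\vol(m).
$$
\end{lemma}

We first derive the theorem. Since $N\times[0,1]$ embeds in any ball of $\R^n$, some chain with one link embeds in a Darboux chart of $M$. Suppose that $\iota$ embeds a finite chain $\ck$ lying over $[0,\ell]$. The open set $M'=M\setminus\iota(\ck)$ is connected, because $\ck$ has arbitrarily small neighbourhoods $O$ with $O\setminus \ck$ connected. Let $v$ be its volume. By Vitali's covering theorem, $M'$ contains finitely many disjoint boxes $D^*B_i$ of total volume at least $v/2$, where the $B_i$ are closed Euclidean $n$-balls. Each box is embedded together with a neighbourhood.

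For small $\eps$, the Lagrangian $L_0=\iota(N\times[0,\ell+\eps])$ avoids the boxes. Join its top boundary to each $\partial B_i$ by disjoint arcs of $M'$. We choose them to meet $L_0$ and the boxes only at their ends, and to run inside the prolonged zero-sections near these ends. Near each end, take a Darboux chart in which the zero-section is $\R^n$ and the arc is a coordinate axis. As the linear symplectic group is connected, Moser's argument extends the two charts to one chart along the arc. This thickens the arc to a Lagrangian band. Attaching the bands and slightly enlarged balls $B_i$ to $L_0$, we get a Lagrangian boundary connected sum $L$. We identify it with $N\times[0,\ell+1]$, keeping the old parametrization near $N\times[0,\ell]$.

By the relative form of Weinstein's theorem, a neighbourhood of the zero-section of $T^*L$ embeds in $M$, in agreement with $\iota$ near $N\times[0,\ell]$ and with the boxes near the $B_i$. These maps glue to a symplectic immersion of a neighbourhood of the compact set $\ck\cup L\cup\bigcup D^*B_i$. It is injective on this set, hence on a smaller neighbourhood. The latter contains $D^*(N\times[\ell,\ell+1],m)$ for a metric $m$ which is the Euclidean one on the $B_i$ and is very small away from them.

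The cotangent lift of the map of lemma \ref{crumple} now extends $\iota$ to a longer chain, whose complement has volume at most $(1-c/2)v$. Repeating this step indefinitely proves the theorem. \cqfd

\subsection{Corrugations: proof of lemma \ref{crumple}.}
Put $v_0=\vol(m)/\vol(g)$. To a metric $k$ on $N$ we associate $\bar k=k+A_k^2dx^2$, where the function $A_k$ is defined by $A_k\,d\vol_k=v_0\,d\vol_g$. In the first two steps, $J$ is a compact interval and the diffeomorphisms of $N\times J$ are supported in the interior.

\medskip\noindent{\it Step 1 : Straightening.} Let $m'$ be a metric on $N\times J$. Call $k_x$ its restriction to $N\times\{x\}$, and $A_x$ the restriction of $1/|dx|_{m'}$. We claim that there are disjoint intervals $I_i\subset J$ of total length $|J|/2$, points $z_i\in I_i$ and a diffeomorphism $\psi$ such that
$$
\psi^*m'\geq \tfrac12(k_{z_i}+A_{z_i}^2dx^2)\quad\text{on }N\times I_i .
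$$
Cut $J$ into short intervals, with midpoints $z_i$ and middle halves $I_i$. The curves orthogonal to the levels of $x$ define maps $\psi_{z_i,x}:N\to N$ from level $z_i$ to level $x$. On the $i$-th interval, set $\psi(q,x)=(\psi_{z_i,z_i+\chi(x)(x-z_i)}(q),x)$, where $\chi$ is a cut-off function equal to $1$ on $I_i$. Then $\psi^*m'=k_{z_i}+A_{z_i}^2dx^2$ along $x=z_i$, and the claim follows by uniform continuity.

\medskip\noindent{\it Step 2 : One corrugation.} This step adapts \cite{N54,Ku}. Let $\theta$ be a function on $N$ and $k'=k+d\theta^2$. We claim that there are a diffeomorphism $\psi$ of $N\times J$ and a finite union of intervals $I$ with
$$
|I|\geq |J|/4,\qquad \psi^*\bar k\geq \tfrac16\,\overline{k'}\ \text{ on }N\times I .
$$
Let $\chi$ be a cut-off function equal to $1$ on an interval $J'$ of length $\frac34|J|$. For large $\nu$, the map
$(q,x)\mapsto\big(q,x+\chi(x)\sin(\nu\theta)/(\nu A_k)\big)$
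is a diffeomorphism. On $N\times J'$ it preserves the volume, and it pulls $\bar k$ back to
$$
k+\big(A_kdx+\cos(\nu\theta)d\theta\big)^2+O(1/\nu).
$$
The new levels carry the metric $k_\nu=k+\cos^2(\nu\theta)d\theta^2+O(1/\nu)$. Since the volume form is unchanged, $1/|dx|\geq A_{k'}-O(1/\nu)$.

We now reparametrize the levels. For $s\geq0$, let $l(s)\geq\frac2\pi\sqrt{1+s}$ be the mean value of $t\mapsto\sqrt{1+s\cos^2t}$. There is a smooth function $\gamma(s,t)$, periodic in $t$, with $1+s\,\partial_t\gamma=\sqrt{1+s\cos^2t}/l(s)$. Using the metric $k$ and $s=|d\theta|^2$, put
$$
f(q)=\exp_q\big(\nu^{-1}\gamma(s,\nu\theta)\nabla\theta\big).
$$
Up to $O(1/\nu)$, $f$ is the identity, $Df$ is the identity on $\ker d\theta$, and $Df$ multiplies $\nabla\theta$ by $\sqrt{1+s\cos^2\nu\theta}/l(s)$. So for large $\nu$, $f$ is a diffeomorphism, isotopic to the identity by scaling $\gamma$. Since $\pi^2/4<3$, we also have $f^*k'\leq 3k_\nu$. Compose with $f^{-1}$ on the levels over a subinterval of $J'$ of length $|J|/2$, and use the isotopy on both sides. Over this subinterval $k_x\geq k'/3$ and $A_x^2\geq A_{k'}^2/3$. Step 1 then gives the claim.

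\medskip\noindent{\it Step 3 : Conclusion.} By Moser's theorem, a diffeomorphism supported in the interior makes the volume form of $m$ equal to $v_0\,d\vol_g\,dx$ on $N\times[\frac14,\frac34]$. After step 1, we have $m\geq\frac12\overline{k_i}$ over finitely many intervals $I_i$ of total length $\frac14$. Choose $R$ with $R^2g>k_i$ for all $i$. By Nash's embedding theorem \cite{N56}, $R^2g-k_i$ is a sum of $d$ squares $d\theta^2$, where $d$ depends only on $n$. Applying step 2 once for each square, we obtain a diffeomorphism $\psi$ and a finite union of intervals $I$ with
$$
|I|\geq4^{-d-1},\qquad \psi^*m\geq \tfrac12\,6^{-d}\big(R^2g+v_0^2R^{2-2n}dx^2\big)\ \text{ on }N\times I .
$$
Reparametrize $x$ so that lengths in $I$ are multiplied by $v_0R^{-n}$. It remains to take $a=R\,(2\cdot6^d)^{-1/2}$ on the new set $I$, and $a$ small enough elsewhere. \cqfd

\section{Applications to Hamiltonian dynamics}\label{dynsec}
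Let $M$ be closed and connected. We fix $F_0$ and $\cy=Y\times Z$ as given by theorem \ref{dec} and proposition \ref{flow}. On $\cy$, which has full volume in $M$, the map $F_0$ has one positive exponent, one negative exponent and $2n-2$ zero exponents. We perturb it in three stages:
\begin{itemize}
\item Split the central exponents over a small part of $Z_0$, in a way which survives the later perturbations.
\item By much smaller perturbations, merge larger and larger parts of $\cy$ into one ergodic component.
\item Pass to the limit. Ergodicity spreads the exponents over $M$.
\end{itemize}

\subsection{Preliminaries: weighted perturbations.}\label{prelim}
Fix a smooth function $V_0$ on $\cy$. A {\it weight} is a smooth compactly supported first integral $b\geq0$ of $\Phi^t$ whose derivatives of order at most $3$ are bounded by $1$. Set
$$
F_b=F_0\circ P,\qquad P=\phi^1_{b^{12}V_0}.
$$
The components of $Y\times\{b>0\}$ are invariant under $F_b$, and $F_b=F_0$ elsewhere.

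The following conventions hold in this section. At a point $p\in\cy$, $O(b^j)$ is a quantity bounded by $Cb(p)^j$, and $o(1)$ is a quantity which tends to $0$ with $b(p)$. Both are uniform in the weight and locally uniform in $p$. A statement holds {\it for small weights} if it holds whenever $b$ is less than some positive continuous function on $Z$. We complete the norms of proposition \ref{flow} by declaring $U,S$ orthonormal and orthogonal to $E^c_0$.

\begin{lemma}\label{split}
For small weights, $F_b$ preserves a continuous splitting $\R e^u\oplus E^c\oplus\R e^s$, with $e^u=U+O(b^8)$ and $e^s=S+O(b^8)$. It multiplies $e^u$ by at least $e^{\tau/2}$ and $e^s$ by at most $e^{-\tau/2}$, and $\|DF_b^{\pm1}|_{E^c}\|\leq e^{\tau/8}$.
\end{lemma}

\pf The vector field of $b^{12}V_0$ is $O(b^{11})$, and its first two derivatives are $O(b^9)$. So $P$ changes $b$ by a factor $1+o(1)$, and $DP=\id+O(b^9)$. Consider the lines spanned by $U+v$, with $v\perp U$ and $\|v\|\leq b^8$. The map $DF_0$ contracts $v$ by $e^{-9\tau/10}$. Therefore $DF_b$ preserves this family of lines and acts on it as a contraction. The invariant section is $e^u$. We get $e^s$ from $F_b^{-1}$, and we take for $E^c$ the symplectic orthogonal of $e^u$ and $e^s$. The rates differ from those of $F_0$ by $o(1)$. \cqfd

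We always normalize the $U$-component of $e^u$ and the $S$-component of $e^s$ to be $1$.

\paragraph{A closed model.} In order to quote results about closed manifolds, choose a regular value $c>0$ of $G$, smaller than the values of $G$ on $\mathrm{supp}\, b$. The set $\check Z=\{(\zeta,z)\in Z\times\R\,|\,G(\zeta)=c+z^2\}$ is a closed manifold made of two copies of $\{G\geq c\}$. The map $F_b$ lifts to a diffeomorphism of $Y\times\check Z$, equal to $F_0\times\id$ near $z=0$. It preserves a smooth volume: take the Leray density of the hypersurface, multiplied by a positive function of $z$ equal to $2|z|$ outside a small neighbourhood of $0$.

By lemma \ref{split} and proposition \ref{flow}, a large iterate of this lift is partially hyperbolic. It is also center bunched, which means that the stable and unstable rates dominate the product of the norms of the central derivative and of its inverse. In particular $e^u$ and $e^s$ are uniquely integrable and define continuous flows. The orbits of the group generated by these two flows are the {\it accessibility classes}.

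\begin{thm*}[Burns--Wilkinson \cite{BW}, section 5]
For a $C^2$ partially hyperbolic center bunched diffeomorphism of a closed manifold, suppose that a measurable set coincides almost everywhere with a union of stable leaves, and also with a union of unstable leaves. Then its set of Lebesgue density points is a union of accessibility classes.
\end{thm*}

By Hopf's argument, this applies to the measurable sets which are invariant under an iterate of $F_b$.

\subsection{Accessibility.}
We need to know how the two flows move $\zeta$, even where $b$ is about to vanish. Put $\hat E=E\oplus\R$ and $D\hat\Phi=D\Phi\oplus1$, with the quotient norm on $E=E^c_0/\R X$. Define
$$
jV_0=(\pi X_{V_0},V_0)\in\hat E,\qquad K_\zeta:\hat E\to E,\quad K_\zeta(v,a)=b^{12}v+a\,\pi X_{b^{12}} .
$$
Then $\pi X_{b^{12}V_0}=K_\zeta(jV_0)$. Since $F_0$ is symplectic and preserves $b$, we have $D\Phi\circ K_\zeta=K_{\Phi(\zeta)}\circ D\hat\Phi$. Note also that a vector of size $O(b^{13})$ has the form $K_\zeta(o(1))$.

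On $\hat E$-valued functions, consider the operators
$$
(\ct_uf)(F_0p)=e^{-T(\zeta)}D\hat\Phi(\zeta)f(p),\qquad (\ct_sf)(p)=e^{-T(\zeta)}D\hat\Phi(\zeta)^{-1}f(F_0p),
$$
where $p=(y,\zeta)$. They are contractions over each compact invariant set. Hence
$$
\sigma^u=\sum_{i\geq1}\ct_u^i(U\,jV_0),\qquad \sigma^s=-\sum_{i\geq0}\ct_s^i(S\,jV_0)
$$
are continuous. They are linear in $V_0$ and do not depend on $b$.

\begin{lemma}\label{first}
Where $b>0$, we have $\pi e^u=K_\zeta(\sigma^u+o(1))$ and $\pi e^s=K_\zeta(\sigma^s+o(1))$.
\end{lemma}

\pf The invariance of $e^u$ and the estimates of lemma \ref{split} give
$$
\pi e^u(F_bp)=e^{-T(\zeta)}D\Phi(\zeta)\big[\pi e^u(p)+K_\zeta(U\,jV_0)(p)\big]+O(b^{17}).
$$
Follow the orbit $p_i=F_b^ip=(y_i,\zeta_i)$ for $-l\leq i\leq0$, where $l=\lfloor1/b(p)\rfloor$. Along it, $b$ and $G$ vary by $O(b^{10})$, and $K_{\zeta_{i+1}}-K_{\Phi(\zeta_i)}=O(b^{21})$. So we can write $\pi e^u(p_i)=K_{\zeta_i}v_i$, where $v_{-l}=O(b^{-4})$ and
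$$
v_{i+1}=e^{-T(\zeta_i)}D\hat\Phi(\zeta_i)\big[v_i+U\,jV_0(p_i)\big]+O(b^5)+O(b^9)\|v_i\| .
$$
This recursion is uniformly contracting. The initial value and the errors thus contribute $o(1)$ to $v_0$. What remains is the series defining $\sigma^u$, evaluated along the orbit of $F_b$. It is dominated by a geometric series, and each of its terms differs by $o(1)$ from the corresponding term for $F_0$. The proof for $e^s$ is the same. Its series starts at $i=0$ because $F_b^{-1}=P^{-1}\circ F_0^{-1}$. \cqfd

A {\it word} $\gamma$ is a finite list of times, during which one follows alternately $U$ and $S$. Starting from $y_0$, it draws a path in $Y$. Let $D(\gamma,\zeta)\in\hat E$ be the sum of the integrals of $\sigma^u(\cdot,\zeta)$ over the unstable legs and of $\sigma^s(\cdot,\zeta)$ over the stable legs. Now read the same word with $e^u$ and $e^s$, starting from $(y_0,\zeta)$. For words in a bounded family, the $Y$-coordinate of the endpoint changes by $O(b^8)$. Moreover $K$ varies by $O(b^{18})$ along the way, so the $Z$-coordinate of the endpoint is
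\begin{equation}\label{move}
\zeta+K_\zeta\big(D(\gamma,\zeta)+o(1)\big).
\end{equation}
To adjust endpoints in $Y$, we use the following identity. It holds for $A\in\mathrm{SL}_2(\R)$ near the identity and any $a,a'$ with $aa'=A_{11}-1$:
\begin{equation}\label{word}
A=e^{(A_{21}-a')U/A_{11}}\;e^{aS}\,e^{a'U}\;e^{(A_{12}-a)S/A_{11}} .
\end{equation}

\begin{definition}
We say that $V_0$ twists at $\zeta$ if there are a Euclidean norm on $\hat E$ and a continuous family of words $\gamma_v$, indexed by its closed unit ball, which draw loops at $y_0$ and satisfy $\|D(\gamma_v,\zeta)-v\|<1$.
\end{definition}

This condition is open in $\zeta$. On a compact set of points $\zeta$, it persists when we add to $V_0$ a function $V$ with $|UV|_*$ and $|SV|_*$ small enough.

\begin{prop}\label{erg}
Assume that $V_0$ twists at every point of $Z$. For small weights, all the iterates $F_b^q$, $q\geq1$, are ergodic on each component of $Y\times\{b>0\}$.
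\end{prop}

\pf Taking $A=e^z$ and $a=|A_{11}-1|^{1/2}$ in (\ref{word}), we get a continuous family of words $\gamma'_z$ which represent $e^z$ and shrink to zero with $z\in\mathfrak{sl}_2(\R)$. For $z$ in a small closed ball, the concatenations still satisfy $\|D(\gamma_v\gamma'_z,\zeta)-v\|<1$. Finitely many such families suffice on any compact subset of $Z$.

Let $b(\zeta)>0$. Identify $E$ with $(\ker K_\zeta)^\perp$ by means of $K_\zeta$, and restrict $v$ to the unit ball of this subspace. Read $\gamma_v\gamma'_z$ with $e^u,e^s$ from $(y_0,\zeta)$. By (\ref{move}), the endpoint has coordinates $(z+o(1),v+v')$ relative to $(y_0,\zeta)$, with $\|v'\|<1$ for small weights. By Brouwer's theorem, these endpoints cover a neighbourhood of $(y_0,\zeta)$. The class of $(y_0,\zeta)$ is an orbit of a group of homeomorphisms and has non-empty interior, so it is open.

Any $y\in Y$ is joined to $y_0$ by a word of bounded size. Append $\gamma_z'$ to it and apply Brouwer's theorem in the variable $z$. We find that the class of $(y,\zeta)$ contains a point $(y_0,\zeta')$ with $\zeta'=\zeta+O(b^8)$, hence $b(\zeta')>0$. All the classes which meet $Y\times\{b>0\}$ are therefore open, and each component lies in a single class. The theorem of Burns and Wilkinson concludes. \cqfd

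\begin{lemma}\label{twist}
Let $C\subset O\subset Z$, with $C$ compact and $O$ open and relatively compact. For any $V_0$, there is a function $W$ supported in $Y\times O$ such that $V_0+UW$ twists on $C$. One can make $|W|_*$, $|UW|_*$, $|U^2W|_*$ and $|SUW|_*$ arbitrarily small.
\end{lemma}

\pf Fix a small $t_0>0$, with $3t_0<T$ on a compact invariant set containing $O$. Choose functions $f_1,\dots,f_l$ of $(t,\zeta)$, supported in $]-t_0,t_0[\,\times O$, such that the vectors $\hat f_i(\zeta)=(-\partial_tf_i,X^w_{f_i},f_i)(0,\zeta)$ span $\hat E$ for all $\zeta\in C$. Let $\beta_i(u,s)$ be the $u$-derivative of a function supported in $\{|u-10i|<4,\ |s-1|<\frac12\}$, with $\beta_i=us-10i$ near the segment $\{|u-10i|\leq1,\ s=1\}$. In the coordinates (\ref{box}), put
$$
V=\eps r\sum_i\beta_i(u/r,s/r)f_i(t,\zeta).
$$
Then $V=UW$, and the four quantities of the statement are $O(\eps)$ uniformly in $r$. We fix $\eps$ and let $r$ tend to $0$.

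For $a$ in the unit ball of $\R^l$, put $u_i=r(10i+a_i)$ and concatenate the quadrilaterals $e^{u_iU}e^{rS}e^{-u_iU}e^{-rS}$. Their corners lie within $O(r^2)$ of the points $(u,s)=(u_i,0)$, $(u_i,r)$, $(0,r)$, $(0,0)$ of $\{t=0\}$. Close the path by (\ref{word}), taking $r/4$ for the first stable time. The closing legs have length $O(r)$ and stay in $\{|s|<r/2\}$, where $V=0$. We obtain loops $\gamma_a$ which depend continuously on $a$. There are three contributions to $D(\gamma_a,\zeta)$ for the function $V_0+V$.
\begin{itemize}
\item The function $V_0$ contributes $o(r)$. Indeed its $\sigma^u,\sigma^s$ are continuous, and the signed sums of the unstable and of the stable times of $\gamma_a$ are $O(r^2)$.
\item The terms of index $i\geq1$ in the series of $V$ contribute $o(r)$. Indeed they are dominated by a geometric series independent of $r$. Each of them vanishes on the loop for small $r$, because $y_0$ is not periodic and $3t_0<T$.
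\item The term $-S\,jV$ integrates to the values of $jV$ at the ends of the stable legs. Only the corners $(u_i,r)$ matter. Since $u\partial_u-s\partial_s$ kills $us$, they contribute $-\eps r\sum a_i\hat f_i(\zeta)+O(r^2)$.
\end{itemize}
Thus $a\mapsto D(\gamma_a,\zeta)/r$ converges to a surjective linear map, uniformly for $\zeta\in C$. Composing with a linear right inverse, we see that $V_0+V$ twists on $C$ for small $r$. \cqfd

\subsection{Lyapunov exponents and $u$-states.}
For a volume-preserving diffeomorphism $F$ of $M$, let $\Lambda_j(F)$ be the integral of the sum of its $j$ largest exponents. It equals $\inf_l\frac1l\int\log\|\wedge^jDF^l\|$, so it is upper semicontinuous in the $C^1$-topology. Lower bounds will come from Gibbs $u$-states, whose properties we recall (see \cite{PS} and \cite[section 11.2]{BDV}).

Let $f$ be a smooth diffeomorphism of a closed manifold. Let $\ca$ be a compact attracting set with a dominated splitting $E^{cs}\oplus\R e$, where $e$ is uniformly expanded and normalized by a smooth $1$-form. Write $Df\,e=\lambda\cdot e\circ f$. A {\it $u$-state} is a finite invariant measure on $\ca$ whose conditional measures on the orbits of $e$ are absolutely continuous.
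\begin{enumerate}
\item[(U1)] The conditional densities are proportional to $\prod_{i\geq1}(\lambda\circ f^{-i})^{-1}$, in the sense of ratios along an orbit. Hence, for all smooth functions $\psi$,
$$\int(e\psi+\kappa\psi)\,d\mu=0,\qquad\text{where }\ \kappa=-\sum_{i\geq1}e(\log\lambda\circ f^{-i}).$$
\item[(U2)] The $u$-states of mass $1$ form a compact convex set, which depends upper semicontinuously on $f$ in the $C^2$-topology.
\item[(U3)] For Lebesgue almost every point of the basin of $\ca$, all the limits of the empirical measures are $u$-states.
\end{enumerate}

For $1\leq j\leq n$, let $\cg_j$ be the bundle of isotropic $j$-planes of $T\cy$. We apply the above to the action of $DF_b$ on $\cg_j$, pulled back to the closed model. The planes $L\ni e^u$ form an attracting set $\ca_j$. Its basin consists of the planes not contained in $E^c\oplus\R e^s$, and has full measure. A plane of $\ca_j$ is the sum of $\R e^u$ and of a subspace of $E^c$. So the fibres of $\cg_j$ are expanded by at most $e^{\tau/4}$ along $\ca_j$, and $e^u$ lifts to a dominating expanded vector field $\tilde e$ on $\ca_j$.

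Denote by $\det(A|L)$ the factor by which a linear map $A$ multiplies volumes in $L$. Let $I_j(b)$ be the set of the numbers
$$
\int\big(\log\det(DF_b|L)-T\big)\,d\mu ,
$$
where $\mu$ is a $u$-state on $\ca_j$ which projects to the symplectic volume of $Y\times\{b>0\}$ (in one of the two sheets of the closed model). This set is compact and does not depend on the metric. Put $\bar T=\int_\cy T\,d\vol=\Lambda_1(F_0)>0$.

\begin{lemma}\label{robust}
For small weights, $\Lambda_j(F_b)-\bar T\in I_j(b)$. If $b'$ is another weight and $\eps>0$ is small enough, $I_j(b+\eps b')$ lies in any prescribed neighbourhood of $I_j(b)$.
\end{lemma}

\pf Over $\{b=0\}$ the central exponents vanish. So this region contributes nothing to $\Lambda_j(F_b)-\bar T$, and the integral above vanishes for any invariant measure of $\ca_j$ lying over it.

At an Oseledets regular point, the $j$ largest exponents are realized by some isotropic plane. The isotropic planes with slower growth thus form a proper analytic subset, which has measure zero. Take a smooth measure on $\cg_j$ over the volume of $Y\times\{b>0\}$, and a limit $\mu$ of the Ces\`aro averages of its iterates. By (U2) and (U3), $\mu$ is a $u$-state. By dominated convergence, the corresponding number is $\Lambda_j(F_b)-\bar T$.

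For the second assertion, we use one closed model for all $\eps$. By (U2), a limit as $\eps\to0$ of measures defining $I_j(b+\eps b')$ is a $u$-state for $F_b$. Its part over $\{b>0\}$ gives an element of $I_j(b)$, and the rest contributes zero. \cqfd

\subsection{Proof of theorem \ref{main}.}\label{mainsec}
Put $\Gamma_j=\frac12(j-1)(2n-j)$, so that $\Gamma_1=0$ and $\Gamma_j-\Gamma_{j-1}=n+1-j$. We admit for now the following lemma.

\begin{lemma}\label{hard}
There are a smooth function $V_*$ on $\cy$, a smooth function $b_1\geq0$ with compact support in $Z_0$, and $\varpi>0$, with the following properties. The function $V_*$ twists on $\mathrm{supp}\,b_1$. If $V_0=V_*$ over $\mathrm{supp}\,b_1$, then for all small $\eps_1>0$ and $1\leq j\leq n$,
$$
I_j(\eps_1b_1)\subset J_j:=\eps_1^{24}\varpi\cdot\left]\Gamma_j-\tfrac1{10},\Gamma_j+\tfrac1{10}\right[ .
$$
\end{lemma}

The function $V_*$ twists on a compact neighbourhood $C_0$ of $\mathrm{supp}\,b_1$. Cover the closure of $Z\setminus C_0$ by compact sets $C_1,C_2,\dots$, which have locally finite, relatively compact neighbourhoods disjoint from $\mathrm{supp}\,b_1$. Apply lemma \ref{twist} to each $C_i$ in turn, with corrections so small that the twisting on the previous sets persists in the limit. We get a function $V_0$ which twists everywhere and equals $V_*$ over $\mathrm{supp}\,b_1$.

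For $k\geq2$, let $b_k\geq 0$ be a smooth function of $G$, positive exactly on $\{G>1/k\}$. We choose numbers $\eps_k>0$ inductively, and put
$$b^{(k)}=\eps_1b_1+\dots+\eps_kb_k,\qquad F_k=F_{b^{(k)}}.$$
We take them so small that all the $b^{(k)}$ are small weights, and that $(b^{(k)})^{12}V_0$ converges in $C^\infty(M)$ to a small function $V$. Then $F_k$ converges to the Hamiltonian diffeomorphism $F=\phi_H^1\circ\phi_V^1$, which is close to the identity. At each step we may also force $F$ to lie in any prescribed neighbourhood of $F_k$. We use this freedom twice.

\medskip\noindent{\it Ergodicity.} Let $(f_i)$ be continuous functions with compact support in $\cy$ and zero mean, dense among the functions of $L^2(M)$ with zero mean. Suppose that $i,q\leq k$ and that $f_i$ is supported in one component of $Y\times\{b^{(k)}>0\}$. By proposition \ref{erg}, some Birkhoff average of $f_i$ under $F_k^q$ has $L^2$-norm less than $1/k$. This is an open condition on $F_k$, and we impose it on $F$. Since $Z$ is connected, each pair $(i,q)$ is concerned for all large $k$. The projection of $f_i$ on the $F^q$-invariant functions therefore vanishes, and every $F^q$ is ergodic.

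\medskip\noindent{\it Exponents.} By lemmas \ref{robust} and \ref{hard}, we can keep $I_j(b^{(k)})\subset J_j$ at every step. Hence $\Lambda_j(F_k)-\bar T\in J_j$ for all $k$. Upper semicontinuity at $F$ gives $\Lambda_j(F)-\bar T\geq\inf J_j$. Upper semicontinuity at $F_1$ gives $\Lambda_j(F)-\bar T\leq\sup J_j$, provided $F$ is close enough to $F_1$. Since $F$ is ergodic, its exponents $\lambda_1\geq\dots\geq\lambda_{2n}$ are constant, and
$$
\left|\frac{\vol(M)\,\lambda_j}{\eps_1^{24}\varpi}-(n+1-j)\right|\leq\frac15\qquad(2\leq j\leq n).
$$
For small $\eps_1$, the exponent $\lambda_1$ is close to $\bar T/\vol(M)$. So $\lambda_1>\dots>\lambda_n>0$, and the other exponents are their opposites.

Finally, by Pesin's theorem \cite{Pe}, a smooth ergodic hyperbolic measure splits into $q$ cyclically permuted pieces, on which $F^q$ is Bernoulli. As $F^q$ is ergodic, $q=1$. \cqfd

\subsection{Reeb flows: proof of theorem \ref{reeb}.}
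Normalize the period to $1$ and let $(M,\om)$ be the quotient by the circle action. The circle bundle is trivial outside the zero set $\Delta$ of a generic section of the associated line bundle. This set has codimension $2$, so we can take the chain of theorem \ref{dec} in the connected manifold $M\setminus\Delta$. Let $t$ be the fibre coordinate over $M\setminus\Delta$. Let $H_t'$ be a periodic Hamiltonian generating $F$, obtained by running first $V$ and then $H$.

Both $H$ and $V$ are sums of series with compactly supported terms in $M\setminus\Delta$, and each term may be taken as small as we wish. So we can arrange that $H'_t\,dt$ extends by zero to a small smooth form on the whole bundle. Then $\alpha=\alpha_0-H'_t\,dt$ is a contact form, and $\ker d\alpha$ is spanned by $\partial_t+X_{H'_t}$ over $M\setminus\Delta$. Up to a null set, the Reeb flow of $\alpha$ is thus a special flow over $F$. It is therefore ergodic and hyperbolic, and such a contact flow is Bernoulli \cite{KB}. By Gray's theorem, $\alpha$ is isomorphic to $f\alpha_0$ with $f$ close to $1$.

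On the unit cotangent bundle of $S^d$, the form $f\alpha_0$ is induced on the radial graph of $f$. This hypersurface is fibrewise strictly convex, so it defines the required Finsler metric. \cqfd

\section{The central exponents.}\label{hardsec}
It remains to prove lemma \ref{hard}. We work in the model $Y\times E$, with $F_0(y,\zeta)=(ye^{TX},\zeta)$ and $T$ the constant of proposition \ref{flow} iii). Lemma \ref{twist} holds there with the same proof. Fix $(\rho_0,w_0)\in Z_0$. For small $\eps$, a compactly supported function $V$ on the model is transplanted to $Y\times Z_0$ by
$$
V^\eps(y,\rho_0+\eps\rho',w_0+\sqrt\eps\,w')=\eps V(y,\rho',w').
$$
This multiplies $jV$ by a constant invertible matrix, so it does not affect twisting. Its purpose is to make the perturbation almost tangent to the central leaves.

\subsection{A second order formula.}
Identify $E^c_0=\R X\oplus E$ with the standard symplectic space $\R^{2n-2}$, with its complex structure $J$. Let $V=UW$, where $W$ has compact support. Put $X_V^c=J\nabla^cV$ and $B^c=J\,\mathrm{Hess}^cV$, the derivatives being central. For a matrix $B$ and a plane $L$, define $\tr_LB$ and $Q(B,L)$ by
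$$
\log\det(e^{\delta B}|L)=\delta\,\tr_LB+\delta^2Q(B,L)+O(\delta^3).
$$
They are respectively linear and quadratic in $B$. For an isotropic plane $L\subset E^c_0$, set
$$
q_W(\zeta,L)=\int_Y\Big(Q(B^c,L)+\tfrac12\tr_L(X_V^c\cdot B^c)\Big)dy ,
$$
where the dot denotes differentiation. The returns of the orbits to the support of $W$ are measured by
$$
\ce(W)=\sum_{i\geq1}e^{-iT}\int|W|_*\;|U^2W|_*\circ F_0^{-i}\;dy\,d\zeta .
$$

\begin{lemma}\label{second}
Let $O\subset E$ be a bounded open set such that $V$ and $dV$ vanish outside $Y\times O$. For $F=F_0\circ\phi^\delta_{V^\eps}$, let $\mu_\delta$ be a $u$-state on $\ca_j$ which projects to the invariant volume $\frac\rho{\rho_0}dy\,d\zeta$ of $Y\times O$. As $\delta\to0$, every limit value of $\delta^{-2}\int(\log\det(DF|L)-T)\,d\mu_\delta$ lies within $C\ce(W)+O(\sqrt\eps)$ of the interval
$$
\Big[\int\min_Lq_W(\zeta,L)\,d\zeta,\ \int\max_Lq_W(\zeta,L)\,d\zeta\Big].
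$$
Here $L$ ranges over the isotropic $(j-1)$-planes of $E^c_0$, and $C$ does not depend on $W$ or $\eps$.
\end{lemma}

\pf In this proof, the terms $O(\cdot)$ are uniform in $\eps$, while the terms $o(\cdot)$ refer to $\delta\to0$ with $\eps$ fixed. By (\ref{ham}), in the coordinates of the model,
$$
X_{V^\eps}=X_V^c+\frac\eps{2\rho}(UV\,S-SV\,U).
$$
The frame $(\sqrt\eps\,U,\ \sqrt\eps\,S/2\rho,\ X,\partial_{\rho'},\partial_{w'})$ is symplectic for $\om/\eps$. We use it to trivialize $\cg_j$, and we compute determinants by declaring it orthonormal. In this frame $DF_0=\mathrm{diag}(e^T,e^{-T},\id)$. The linearized flow of $V^\eps$ is generated by the matrix $B$ of $v\mapsto[v,X_{V^\eps}]$. Its central block is $B^c$, its first diagonal entry is
$$
a=\partial_{\rho'}V-\frac\eps{2\rho}USV ,
$$
and its off-diagonal blocks are $O(\sqrt\eps)$ together with their derivatives.

\medskip\noindent{\it Step 1 : Expanding the determinant.} By the contraction used in lemma \ref{split}, the angle between $e^u$ and $U$ in this frame is $O(\delta\sqrt\eps)+o(\delta)$. So $\ca_j$ lies within this distance of the set $\ca_j^0$ of the isotropic planes containing $U$. The function $\log\det(DF_0|L)$ reaches its maximum $T$ on $\ca_j^0$. At the planes which concern us, it therefore equals $T+O(\delta^2\eps)+o(\delta^2)$. Taylor's formula for the flow of $V^\eps$ now gives, on $\ca_j$,
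\begin{align*}
\log\det(DF|L)-T={}&\delta a+\tfrac12\delta^2X_{V^\eps}\cdot a+\delta\,\tr_LB^c\\
&+\delta^2\Big(Q(B^c,L)+\tfrac12\tr_L(X_V^c\cdot B^c)\Big)+O(\delta^2\sqrt\eps)+o(\delta^2),
\end{align*}
where $B^c$ is extended by zero on $U$ and $S$. The first two terms do not depend on $L$, and they are derivatives along volume-preserving vector fields. Their integrals vanish.

\medskip\noindent{\it Step 2 : The term of order $\delta$.} Let $\tilde U=(U,0)$ in the trivialization of $\cg_j$. Since $XU=U(X-1)$, we have $B^c=U\cdot A$, where the entries of $A$ are combinations of central derivatives of $W$ of order at most $2$. Put $\psi=\tr_LA$. By (U1),
\begin{equation}\label{ibp}
\int\tr_LB^c\,d\mu_\delta=\int\tilde U\psi\,d\mu_\delta=-\int\big((\tilde e-\tilde U)\psi+\kappa\psi\big)d\mu_\delta .
\end{equation}
Let $\tilde F_0$ and $\tilde X$ be the lifts of $F_0$ and $X_{V^\eps}$ to $\cg_j$. The map $\tilde F_0$ multiplies $\tilde U$ by $e^T$. It preserves the $S$, central and vertical directions, and along $\ca_j^0$ it expands none of them. A cone of aperture proportional to $\delta$ around $\tilde U$ is thus invariant, and solving the invariance equation to first order gives
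$$
\tilde e-\tilde U=\delta\sum_{i\geq1}e^{-iT}(\tilde F_0^i)_*[\tilde U,\tilde X]'+o(\delta),
$$
where the prime removes the $U$-component. The $S$-component of $[\tilde U,\tilde X]$ is $O(\eps)$. Its central and vertical components are bounded by $C|UV|_*+O(\sqrt\eps)$.

Next, the expansion factor $\lambda$ is the $U$-component of $DF\,e^u$. It is thus the restriction to $\ca_1$ of a smooth function defined near $\ca_1^0$. Differentiating this function along $\tilde e$, we get $e^u\log\lambda=\delta\,Ua+o(\delta)$. Hence
$$
\kappa=-\delta\sum_{i\geq1}e^{-iT}(Ua)\circ F_0^{-i}+o(\delta),\qquad |Ua|\leq |UV|_*+O(\eps).
$$
Finally, $\psi$ and its central and vertical derivatives are bounded by $C|W|_*$. All these bounds depend only on the base point, and $UV=U^2W$. So (\ref{ibp}) is at most $\delta\big(C\ce(W)+O(\sqrt\eps)\big)+o(\delta)$ in absolute value.

\medskip\noindent{\it Step 3 : The term of order $\delta^2$.} By (U1), any limit of the $\mu_\delta$ is a $\tilde U$-invariant measure on $\ca_j^0$. The horocycle flow of $Y$ is uniquely ergodic \cite{Fu}. So this limit is the product of $dy$ with a measure on the pairs $(\zeta,L)$, whose first marginal is $(1+O(\eps))\,d\zeta$ on $O$. The integral of the term of order $\delta^2$ becomes the integral of $q_W$ against this measure, which proves the lemma. \cqfd

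\subsection{Isotropic shears.}
We look for $W$ such that $q_W$ hardly depends on $L$. For $\xi\in\R^{2n-2}$, consider the shear $B_\xi v=\langle\xi,v\rangle J\xi$. With subscripts denoting orthogonal projections,
$$
\det(\id+\delta B_\xi|L)^2=\big(1+\delta\langle\xi_L,(J\xi)_L\rangle\big)^2+\delta^2|\xi_L|^2|(J\xi)_{L^\perp}|^2 .
$$
Since $B_\xi^2=0$, this gives
$$
Q(B_\xi,L)=\tfrac12\Big(|\xi_L|^2|(J\xi)_{L^\perp}|^2-\langle\xi_L,(J\xi)_L\rangle^2\Big).
$$

\begin{lemma}\label{gauss}
If $\xi$ is a standard Gaussian vector, the mean of $Q(B_\xi,L)$ is $\Gamma_j$ for every isotropic $(j-1)$-plane $L$.
\end{lemma}

\pf Put $k=j-1$, and write $\xi=(x,y)$ and $J\xi=(-y,x)$ with $x,y\in\R^{n-1}$. The unitary group is transitive on the isotropic $k$-planes, so we may assume that $L$ is spanned by the first $k$ axes. Then
$$
2Q(B_\xi,L)=\Big(\sum_{i\leq k}x_i^2\Big)\Big(\sum_{i\leq k}x_i^2+\sum_{i>k}(x_i^2+y_i^2)\Big)-\Big(\sum_{i\leq k}x_iy_i\Big)^2 .
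$$
Its mean is $k(k+2)+2k(n-1-k)-k=k(2n-1-k)=2\Gamma_j$. \cqfd

\subsection{Proof of lemma \ref{hard}.}
The function $Q(B_\xi,L)$ is a quartic polynomial in $\xi$. Approximating the Gaussian moments, we find vectors $\xi_1,\dots,\xi_l$, all with non-zero $X$-component, such that
$$
\Big|\frac1l\sum_iQ(B_{\xi_i},L)-\Gamma_j\Big|<\frac1{40}
$$
for all $j\leq n$ and all isotropic $(j-1)$-planes $L$. Write $z=(t,\zeta)\in\R^{2n-2}$. Let $\chi(z)$ be a non-zero function with compact support in $\{|t|<t_0\}$, where $t_0<T/3$ is small. Let $\beta\neq0$ be the $u$-derivative of a compactly supported function of $(u,s)$, and let $\beta_1,\dots,\beta_l$ be translates of $\beta$ with disjoint supports. In the coordinates (\ref{box}), define a compactly supported function $W$ by
$$
V=UW=R^{-2}\chi(z)\sum_i\beta_i(u/r,s/r)\cos\big(R\langle\xi_i,z\rangle\big).
$$

The operator $u\partial_u-s\partial_s$ commutes with the scaling by $r$. On the support of the $i$-th term we thus have, uniformly in $r$,
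\begin{align*}
X^c_V&=-R^{-1}\beta_i\chi\sin(R\langle\xi_i,z\rangle)J\xi_i+O(R^{-2}),\\
B^c&=-\beta_i\chi\cos(R\langle\xi_i,z\rangle)B_{\xi_i}+O(R^{-1}).
\end{align*}
The central derivatives of $B^c$ are $O(R)$, but the one along $J\xi_i$ is $O(1)$ because $\langle\xi_i,J\xi_i\rangle=0$. Hence $X^c_V\cdot B^c=O(R^{-1})$. Integration in $t$ replaces $\cos^2$ by $\frac12$ up to $O(R^{-1})$, and we get
$$
q_W(\zeta,L)=r^2\Big(\frac12\|\beta\|_{L^2}^2\int\chi(t,\zeta)^2dt\ \sum_iQ(B_{\xi_i},L)+O(R^{-1})\Big).
$$
This function vanishes for $\zeta$ outside a fixed compact set. Put $\varpi'=\frac12lr^2\|\beta\|_{L^2}^2\|\chi\|_{L^2}^2$. We fix $R$ so large that, for all small $r$, both ends of the interval of lemma \ref{second} lie within $\varpi'/30$ of $\varpi'\Gamma_j$.

Now let $r$ tend to $0$. We have $|W|_*=O(r)$ and $|U^2W|_*=O(1/r)$, and the support of $W$ has volume $O(r^2)$. Since $y_0$ is not periodic and $3t_0<T$, the first return time of this support under $F_0$ tends to infinity. Therefore $\ce(W)=o(r^2)$, and we fix $r$ with $C\ce(W)<\varpi'/100$.

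Take a compactly supported function $b_1\geq0$ on $E$, equal to $1$ on the projection of the support of $W$. By lemma \ref{twist}, there is $W'$ such that $U(W+W')$ twists on $\mathrm{supp}\,b_1$. Observe that
$$
b_1^{12}\,U(W+W')=UW'',\qquad W''=W+b_1^{12}W' .
$$
The quantities $q_W$ and $\ce(W)$ are continuous for the uniform norms of $|W|_*$, $|UW|_*$ and $|U^2W|_*$, on functions with support in a fixed compact set. We take $W'$ so small that, for $W''$, the ends of the interval lie within $\varpi'/25$ of $\varpi'\Gamma_j$, and $C\ce(W'')<\varpi'/50$.

Finally, we fix $\eps$ so small that the transplanted supports lie over $Z_0$, and that the term $O(\sqrt\eps)$ of lemma \ref{second}, for $W''$ and $O=\{b_1>0\}$, is less than $\varpi'/50$. Let $V_*=\big(U(W+W')\big)^\eps$, and regard $b_1$ as a function on $Z_0$. Then $F_{\eps_1b_1}$ is the map of lemma \ref{second} with $\delta=\eps_1^{12}$. The three errors add up to less than $\varpi'/10$. This proves the lemma, with $\varpi$ the product of $\varpi'$ and of the constant ratio between the symplectic volume and $\frac\rho{\rho_0}dy\,d\zeta$. \cqfd

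\end{document}
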